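# A short proof that determinisability of min-plus automata is decidable in exponential space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almagor, Arbel and Sheinvald proved that a min-plus automaton is determinisable if and only if its gaps stay below an explicit primitive recursive bound. We give a short, self-contained proof. It also lowers the bound from non-elementary to doubly exponential, which places the problem in EXPSPACE.

## 1. Introduction

Let $\mathbb Z_\infty=\mathbb Z\cup\{+\infty\}$. All products of vectors and matrices are min-plus products: $(XY)(p,q)=\min_r\,(X(p,r)+Y(r,q))$.

A *min-plus automaton* $\mathcal A$ consists of a set $Q$ of $n$ states, an initial state $q_0$, and a matrix $M(a)\in\mathbb Z_\infty^{Q\times Q}$ for each letter $a$ of a finite alphabet. Let $W\ge1$ be an integer bounding the absolute values of the finite entries. Extend $M$ to words by multiplication. Let $\iota$ be the row vector that is $0$ at $q_0$ and $\infty$ elsewhere, and put
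$$v_x=\iota M(x),\qquad f(x)=\min_q v_x(q),\qquad f_q(y)=\min_r M(y)(q,r).$$

The automaton computes $f$. It is *deterministic* if each row of each $M(a)$ has at most one finite entry. It is *determinisable* if some deterministic automaton computes $f$. This is the model of [1, 2]. Allowing initial weights, final weights and non-accepting states gives an equivalent decision problem [1].

A *gap* is a number $v_x(q)-f(x)$ such that
$$f(xy)=v_x(q)+f_q(y)<\infty\quad\text{for some word }y.$$
It measures how far an optimal run on $xy$ lies above the optimum after reading $x$. A "$B$-gap witness" in the sense of [2] exists exactly when some gap exceeds $B$.

### Previous results

Determinisability was shown to be decidable for unambiguous automata by Mohri [8], for finitely ambiguous automata by Klimann, Lombardy, Mairesse and Prieur [6], and for polynomially ambiguous automata by Kirsten and Lombardy [5]. Over a one-letter alphabet it is coNP-complete [3]. Its equivalence with boundedness of the gaps is folklore; see [4, 1].

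Almagor, Arbel and Sheinvald proved that the general problem is decidable and PSPACE-hard [1]. In [2] they simplified their argument and made it effective. The main theorem of [2] says that $\mathcal A$ is determinisable if and only if no gap exceeds an explicit non-elementary constant. This places the problem in level $\mathbf F_6$ of the fast-growing hierarchy. To our knowledge, [2] has the simplest proof and the best upper bound to date.

### The result

**Theorem.** *Let $B=(3nW)^{2(9n+9)^{n^2}}$. The following are equivalent:*

* *(A) $\mathcal A$ is determinisable;*
* *(B) the gaps of $\mathcal A$ are bounded;*
* *(C) every gap of $\mathcal A$ is at most $B$.*

*When they hold, $f$ is computed by a deterministic automaton with at most $(B+2)^n$ states. Determinisability is decidable in exponential space, with weights written in binary.*

The equivalence remains true if $B$ is replaced by any larger number, so it implies the main theorem of [2]. The constants are compared at the end of Section 6. The only outside result we use is Savitch's theorem, for the space bound.

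### What is borrowed and what is new

Several ideas come from [1, 2]:

* normalising weights along a run;
* a potential defined by which states a continuation can kill;
* stabilising a loop whose states form well-separated blocks;
* bounding nested stabilisations through strongly connected components;
* shortening a minimal word.

Limits and stabilisation of tropical matrices go back to Leung [7] and Simon [11]. Our sequence of scales is in the style of Rackoff [9].

The simplification comes from four changes.

1. We assume that the gaps have some unknown bound, and we work with limits of matrices of $\mathcal A$ itself. This replaces the augmented automaton, the cactus, rebase and jump letters, unfolding, ghost states and witnesses.
2. We prove one inequality (Proposition 5) and apply it twice. This replaces the two parallel developments for "potential" and "charge".
3. One pumping lemma (Lemma 3) replaces the case analysis of separated repeating infixes. It needs two similar positions instead of three, so Ramsey's theorem is not needed.
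4. A pigeonhole choice of scale and one counting lemma (Lemma 4) replace zooming and its ten recursively defined functions.

Sections 2–5 prove the hard implication (B)⇒(C). We show that a certain potential cannot rise much faster than the weight of any run. To do so, we replace a word by a sequence of limit matrices of least total rank. In that sequence the potential must drop between nearby positions that look alike, since otherwise the factor between them could be deleted or pumped. Counting then bounds the total rise. Section 6 contains the routine implications and the algorithm.

## 2. Limits and the potential

**Throughout Sections 2–5, assume that every gap is at most $K$, for some $K\in\mathbb N$.** The value of $K$ will not enter any estimate.

We view a matrix $X$ as a weighted graph on $Q$ whose edges are the finite entries. Cycles are simple and may be loops. For $P\subseteq Q$, let $PX$ be the set of successors of $P$. Let $\|X\|$ be the largest absolute value of a finite entry, or $0$ if there is none. Then $\|XY\|\le\|X\|+\|Y\|$. The support $\operatorname{supp}\alpha$ of a vector is the set of states where it is finite. Adding an integer to a vector or matrix means adding it to every entry.

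Limits are entrywise. A convergent sequence in $\mathbb Z_\infty$ is either eventually constant or tends to $+\infty$. This is convergence in the metric $|2^{-s}-2^{-t}|$, and min-plus products are continuous.

A matrix $X$ is **valid on $P$** if there are words $w_k$ and integers $c_k$ such that $M(w_k)+c_k\to X$ in the rows indexed by $P$. Validity is preserved by adding an integer, by shrinking $P$, and by taking limits in the rows indexed by $P$. Moreover,
$$X\text{ valid on }P\ \text{ and }\ Y\text{ valid on }PX\quad\Longrightarrow\quad XY\text{ valid on }P.\tag{1}$$
Indeed, if $Y=M(y)+d$, then $M(w_ky)+c_k+d\to XY$ in the rows indexed by $P$. The general case follows by a second limit, because these rows of $XY$ depend only on the rows of $Y$ indexed by $PX$.

A **configuration** is a vector with nonempty support of the form $\iota X$, where $X$ is valid on $\{q_0\}$. It is therefore a limit of vectors $v_x+c$. By (1), if $\alpha$ is a configuration and $X$ is valid on its support, then $\alpha X$ is a configuration unless its support is empty.

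A set $U\subseteq P$ is **dense in $P$** if, for every $X$ valid on $P$,
$$PX\ne\emptyset\quad\Longrightarrow\quad UX\ne\emptyset.$$
Informally, no continuation kills $U$ without killing all of $P$. The set $P$ is dense in itself, and a subset of $P$ containing a dense set is dense. A dense subset of a nonempty set is nonempty: take the matrix of the empty word.

**Lemma 1.**

* *(a) If $U$ is dense in $P'$ and $P'$ is dense in $P$, then $U$ is dense in $P$.*
* *(b) If $U$ is dense in $P$ and $X$ is valid on $P$, then $UX$ is dense in $PX$.*
* *(c) For each configuration $\alpha$, the set $\{q:\alpha(q)\le\min\alpha+K\}$ is dense in $\operatorname{supp}\alpha$.*

*Proof.* Part (a) holds because a matrix valid on $P$ is valid on $P'$. Part (b) is immediate from (1).

For (c), let $\bar\alpha$ be $\alpha$ with all entries above $\min\alpha+K$ replaced by $\infty$. It suffices to prove that $\min(\alpha X)=\min(\bar\alpha X)$ for every $X$ valid on $\operatorname{supp}\alpha$. For $\alpha=v_x+c$ and $X=M(y)+d$, this holds because every gap is at most $K$. If $\alpha_k\to\alpha$, then $\bar\alpha_k=\bar\alpha$ for large $k$, so the identity extends to all configurations. It then extends to all valid $X$ by continuity. ∎

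The **potential** of a configuration is
$$\mu(\alpha)=\min\Big\{\max_{q\in U}\alpha(q)\ :\ U\text{ dense in }\operatorname{supp}\alpha\Big\}\in\mathbb Z.$$
Clearly $\mu(\alpha)\ge\min\alpha$, $\mu(\alpha+c)=\mu(\alpha)+c$ and $\mu(\iota)=0$. Whenever the vectors involved are configurations, we also have
$$\mu(\alpha X)\le\mu(\alpha)+\|X\|\qquad\text{if $X$ is valid on }\operatorname{supp}\alpha,\tag{2}$$
$$\mu(\alpha)\le\mu(\gamma)\qquad\text{if }\alpha\le\gamma\text{ and }\operatorname{supp}\gamma\text{ is dense in }\operatorname{supp}\alpha.\tag{3}$$
For (2), take $U$ attaining $\mu(\alpha)$. Then $UX$ is dense by Lemma 1(b), and $\alpha X\le\mu(\alpha)+\|X\|$ on $UX$. For (3), a set attaining $\mu(\gamma)$ is dense in $\operatorname{supp}\alpha$ by Lemma 1(a).

## 3. Pumping a loop

Let $\operatorname{rk}X$ be the Boolean rank of $X$: the least number of rectangles $U\times V$ whose union is the edge set of $X$. It is at most $n$, and it does not increase when rows are set to $\infty$. It also satisfies $\operatorname{rk}(XY)\le\min(\operatorname{rk}X,\operatorname{rk}Y)$, because composing a rectangle with a relation gives a rectangle.

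The next lemma is the standard stabilisation of a tropical matrix.

**Lemma 2.** *Suppose $X$ has no negative cycle. Call a state critical if it lies on a cycle of weight $0$. Then $Z=\lim_k X^{n!\,k}$ exists, and:*

* *(a) $\|Z\|\le 2n\cdot n!\,\|X\|$.*
* *(b) $Z(p,p)=0$ for critical $p$. If $Z(p,q)<\infty$, then some walk of $X$ from $p$ to $q$ visits a critical state.*
* *(c) If some strongly connected component of $X$ contains a cycle but no critical state, then $\operatorname{rk}Z<\operatorname{rk}X$.*

*Proof.* Put $Y=X^{n!}$, which also has no negative cycle. Every state on a cycle of $X$ has a loop in $Y$, of weight $0$ if the state is critical. A closed walk of weight $0$ in $X$ splits into cycles of weight $0$. Hence every cycle of $Y$ through a non-critical state has weight at least $1$.

Define $Z(p,q)$ as the least weight of a walk of $Y$ from $p$ to $q$ that visits a critical state. If finite, it is attained by a walk with fewer than $2n$ edges, and a zero loop pads this walk to any greater length. A walk of length $k$ that avoids critical states splits into a simple path and at least $k/n-1$ cycles. The weights of such walks therefore tend to infinity with $k$. So $Y^k\to Z$, and (a) and (b) follow.

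For (c), let $r$ be the number of strongly connected components of $Y$ that contain a critical state. Each gives a rectangle, namely (states that reach it) × (states reachable from it). The union of these rectangles is the edge set of $Z$, so $\operatorname{rk}Z\le r$.

Every component of $Y$ lies within a component of $X$. By hypothesis, $Y$ therefore has loops in at least $r+1$ components. A rectangle containing $(p,p)$ and $(q,q)$ also contains $(p,q)$ and $(q,p)$, so loops in different components need different rectangles. Hence $\operatorname{rk}X\ge\operatorname{rk}Y>r$. ∎

Two configurations $\alpha,\beta$ are **$D$-similar** if they have the same support, and this support splits into nonempty blocks $C_1,\dots,C_m$ such that:

* $\beta-\alpha$ is a constant $\delta_i$ on each block $C_i$;
* in both vectors, every entry on $C_{i+1}$ exceeds every entry on $C_i$ by more than $2D$.

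The following lemma is the heart of the proof.

**Lemma 3.** *Let $\alpha$ and $\beta=\alpha X$ be distinct $D$-similar configurations with support $P$, where $X$ is valid on $P$ and $\|X\|\le D$. Suppose that $\mu(\beta)\ge\mu(\alpha)$, and that $X(p,p)\le0$ for some $p\in P$. Then there is a matrix $Z$, valid on $P$, such that $PZ$ is dense in $P$ and*
$$\alpha Z\ge\beta,\qquad Z(p,p)=0,\qquad \|Z\|\le2n\cdot n!\,D,\qquad \operatorname{rk}Z<\operatorname{rk}X.$$

*Proof.* We may set the rows of $X$ outside $P$ to $\infty$. Since $PX=P$, all edges then lie within $P$. For each $q\in P$ choose a *parent* $q'$ with $\beta(q)=\alpha(q')+X(q',q)$. Thus $|\beta(q)-\alpha(q')|\le D$.

*Step 1: no edge leads to a higher block, and the least mean weight of a cycle in $C_i$ is $\delta_i$.*

We first show that $|\delta_i|\le D$ for all $i$. Suppose $i$ is least with $\delta_i<-D$, and let $q$ minimise $\alpha$ on $C_i$. Then $\alpha(q')\le\beta(q)+D<\alpha(q)$, so $q'$ lies in a lower block. By the choice of $i$,
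$$\beta(q')\ge\alpha(q')-D\ge\beta(q)-2D,$$
which contradicts the separation of the blocks in $\beta$. The case $\delta_i>D$ is symmetric: take $i$ greatest and let $q$ maximise $\alpha$ on $C_i$.

Every edge $r\to q$ now satisfies $\alpha(q)\le\beta(q)+D\le\alpha(r)+2D$, so it does not lead to a higher block. In particular, each strongly connected component lies within one block. Also $|\alpha(q)-\alpha(q')|\le2D$, so every state lies in the same block as its parent.

An edge $r\to q$ inside $C_i$ has weight at least $\alpha(q)-\alpha(r)+\delta_i$, with equality if $r=q'$. So every cycle in $C_i$ has mean weight at least $\delta_i$. Following parents produces a cycle of mean weight exactly $\delta_i$.

*Step 2: the matrix $Z$.*

Let $\lambda=\min_i\delta_i$. This integer is the least mean weight of a cycle of $X$, so $\lambda\le X(p,p)\le0$. Apply Lemma 2 to $X-\lambda$ to obtain $Z$. It is valid on $P$, by (1) and passage to the limit. Also $PZ\neq\emptyset$, because $X-\lambda$ has a critical state.

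The configurations $\gamma_k=\alpha(X-\lambda)^{n!\,k}$ have support $P$ and converge to $\alpha Z$. For large $k$, the entries of $\gamma_k$ outside $PZ$ therefore exceed $\min\gamma_k+K$. By Lemma 1(c), $PZ$ is dense in $P$.

*Step 3: $\lambda=0$.*

Let $U$ be a dense set attaining $\mu(\alpha)$, and let $C_i$ be the highest block that it meets. Then
$$\mu(\alpha)\le\mu(\beta)\le\max_{q\in U}\beta(q)=\mu(\alpha)+\delta_i,$$
so $\delta_i\ge0$.

By Lemma 1(a,b), the set $UZ$ is dense in $PZ$ and hence in $P$. So it contains a state $q$ with $\alpha(q)\ge\mu(\alpha)$, and this state lies in $C_i$ or a higher block. By Lemma 2(b), some walk from $U$ to $q$ visits a critical state of $X-\lambda$. The walk starts in $C_i$ or below and never moves to a higher block, so it stays in $C_i$. Thus $C_i$ contains a cycle of $X$ of mean weight $\lambda$. This gives $0\le\delta_i\le\lambda\le0$.

*Step 4: the remaining properties.*

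All $\delta_j$ are now nonnegative, so $\alpha X\ge\alpha$. By monotonicity, $\alpha X^k\ge\alpha X$ for all $k\ge1$, and hence $\alpha Z\ge\beta$. The loop at $p$ has weight $0$, so Lemma 2(b) gives $Z(p,p)=0$. Lemma 2(a) gives the bound on $\|Z\|$.

Finally, since $\alpha\ne\beta$, some $\delta_j$ is positive. The block $C_j$ then contains a cycle but no critical state, so $\operatorname{rk}Z<\operatorname{rk}X$ by Lemma 2(c). ∎

## 4. A counting lemma

**Lemma 4.** *Let $h_0,\dots,h_N$ be integers and let $k,L,T$ be positive integers. Colour some of the positions $1,\dots,N$, using fewer than $k$ colours. Suppose that:*

* *(i) $h_t\le h_{t-1}+T$ for all $t\ge 1$;*
* *(ii) $h_{s+L}<h_s$ whenever $s+1,\dots,s+L$ are uncoloured;*
* *(iii) $h_t<h_s$ whenever $s<t$ have the same colour.*

*If $N\ge9k^3L^3T^2$, then $h_N<h_0$.*

*Proof.* Put $R=kLT$. We first show that $h_t-h_s\le R$ for all $s\le t$. Travel from $s$ to $t$ as follows: walk to the next coloured position, jump to the last position $\le t$ of that colour, and repeat, stopping on reaching $t$. No colour is met again after its jump, so there are at most $k$ walks. By (iii), jumps do not increase $h$. Each walk consists of groups of $L$ uncoloured positions followed by at most $L$ further positions. By (i) and (ii), it increases $h$ by at most $LT$. This proves the bound.

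Now suppose $h_N\ge h_0$. Then for all $s\le t$,
$$h_s-h_t\le(h_s-h_0)+(h_N-h_t)\le2R.$$
By (iii), each colour occurs at most $2R+1\le3R$ times, so fewer than $3kR$ positions are coloured. By (ii), any $3RL$ consecutive positions include a coloured one. Hence $N<3kR\cdot3RL=9k^3L^3T^2$. ∎

## 5. The bound on gaps

Define
$$L_0=3nW,\qquad L_{j+1}=L_j^{\,9n+9},\qquad T_j=L_j^2,$$
so that $B=T_{n^2}$. Since $2n\cdot n!\,T_j\le L_j^{n+3}\le L_{j+1}$, we have
$$2n\cdot n!\,L_{j+1}T_j\le T_{j+1}.\tag{4}$$

**Proposition 5.** *Let $\alpha$ be a configuration, let $q\in\operatorname{supp}\alpha$, and let $y$ be a word with $f_q(y)<\infty$. Then*
$$\mu(\alpha M(y))\le\mu(\alpha)+f_q(y)+B/2.$$

*Proof.* Put $b(E)=n\,(n-\operatorname{rk}E)$. A *chain* consists of states $q=p_0,p_1,\dots,p_\ell$ and matrices $E_1,\dots,E_\ell$. Writing $\alpha_t=\alpha E_1\cdots E_t$, we require for $1\le t\le\ell$ that
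$$E_t\text{ is valid on }\operatorname{supp}\alpha_{t-1},\qquad E_t(p_{t-1},p_t)=0,\qquad\|E_t\|\le T_{b(E_t)}.$$
Thus matrices of smaller rank may have larger entries. Each $E_t$ has rank at least $1$. Each $\alpha_t$ is finite at $p_t$, so it is a configuration. The *value* of the chain is $\mu(\alpha_\ell)$.

Take a run of weight $f_q(y)$ from $q$ on $y$. From the matrix of each letter, subtract the weight of the transition that the run takes there. Since $2W\le T_0$, this gives a chain, of value $\mu(\alpha M(y))-f_q(y)$.

Among all chains of at least this value, **choose one that minimises $\sum_t\operatorname{rk}E_t$.** Put $h_t=\mu(\alpha_t)$. It suffices to prove that $h_\ell-h_0\le B/2$.

*Levels and types.* For each position $t\in\{1,\dots,\ell\}$, list $\operatorname{supp}\alpha_t$ in nondecreasing order of $\alpha_t$. Call the differences between consecutive values the *spacings*. The *level* of $t$ is the least $j\ge b(E_t)$ such that no spacing lies in $(T_j,T_{j+1}]$. There are at most $n-1$ spacings, so
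$$j<b(E_t)+n\le n^2.\tag{5}$$
Also $\|E_t\|\le T_j$, and hence $h_t\le h_{t-1}+T_j$ by (2).

The *type* of a position $t$ of level $j$ consists of the state $p_t$, the list, and the sequence of spacings with each spacing above $T_j$ replaced by the symbol "large". The number of types at level $j$ is at most
$$n\cdot n^n\,(T_j+2)^{n-1}\le(2n)^{n+1}L_j^{2n-2}<L_j^{3n}.$$

**Claim 1.** *Let $s$ and $t$ be positions of level $j$ and of the same type, with $s<t\le s+L_{j+1}$. If all positions between them have level at most $j$, then $h_t<h_s$.*

Suppose $h_t\ge h_s$. If $\alpha_s=\alpha_t$, then deleting $E_{s+1},\dots,E_t$ gives a chain of the same value and smaller total rank. So $\alpha_s\ne\alpha_t$.

Put $X=E_{s+1}\cdots E_t$ and $D=L_{j+1}T_j$. Then $X$ is valid on $\operatorname{supp}\alpha_s$ and $\|X\|\le D$. Also $X(p_s,p_s)\le0$, because $p_s=p_t$. Cut the common list of states at the large spacings. In both vectors these spacings exceed $T_{j+1}$, which is at least $2D$ by (4). All other spacings agree. So $\alpha_s$ and $\alpha_t$ are $D$-similar, and Lemma 3 supplies a matrix $Z$ with $Z(p_s,p_t)=0$.

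Replace $E_{s+1},\dots,E_t$ by the single matrix $Z$. Since $\operatorname{rk}Z<\operatorname{rk}X\le\operatorname{rk}E_t$, this lowers the total rank. It also gives $b(Z)\ge b(E_t)+n\ge j+1$ by (5). By (4), therefore,
$$\|Z\|\le 2n\cdot n!\,D\le T_{j+1}\le T_{b(Z)}.$$

For $t\le i\le\ell$, put $\gamma_i=\alpha_sZE_{t+1}\cdots E_i$. Then $\gamma_i\ge\alpha_i$, and $\operatorname{supp}\gamma_i$ is dense in $\operatorname{supp}\alpha_i$. For $i=t$ this is Lemma 3. For larger $i$ it follows by induction, using monotonicity and Lemma 1(b). In particular the later matrices remain valid, so the new sequence is a chain. By (3), its value is at least $h_\ell$. This contradicts minimality and proves Claim 1.

**Claim 2.** *Let $0\le j\le n^2$. If the positions $s+1,\dots,s+L_j$ all have level less than $j$, then $h_{s+L_j}<h_s$.*

For $j=0$ this is vacuous. To pass from $j$ to $j+1$, consider $h_s,\dots,h_{s+L_{j+1}}$ and colour the positions of level $j$ by their types. Apply Lemma 4 with $k=L_j^{3n}$, $L=L_j$ and $T=T_j$. Condition (i) was noted after (5), condition (ii) is the induction hypothesis, and condition (iii) is Claim 1. The sequence is long enough because $9k^3L^3T^2=9L_j^{9n+7}\le L_{j+1}$. This proves Claim 2.

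All levels are less than $n^2$. Cut the positions into consecutive groups of length $L_{n^2}$ and a shorter remainder. By Claim 2, $h$ decreases over each full group. Hence, using (4),
$$h_\ell-h_0\le L_{n^2}\,T_{n^2-1}\le T_{n^2}/2=B/2.\qquad∎$$

**Proof of (B)⇒(C).** Suppose $f(xy)=v_x(q)+f_q(y)<\infty$. Proposition 5 applied to $(\iota,q_0,x)$ gives $\mu(v_x)\le f(x)+B/2$. Applied to $(v_x,q,y)$, it gives
$$v_x(q)+f_q(y)=f(xy)\le\mu(v_{xy})\le\mu(v_x)+f_q(y)+B/2\le f(x)+f_q(y)+B.$$
Hence $v_x(q)-f(x)\le B$. ∎

## 6. The remaining implications and the algorithm

We now drop the assumption that the gaps are bounded. The arguments in this section are standard [8, 4, 1] and are included for completeness.

**Proof of (A)⇒(B).** Fix a deterministic automaton computing $f$. Classify the words $x$ with $f(x)<\infty$ by the state they reach in it and by $\operatorname{supp}v_x$. Choose a representative of each of the finitely many classes. If $x,y,q$ define a gap and $x'$ represents $x$, then
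$$v_x(q)-f(x)=f(xy)-f(x)-f_q(y)=f(x'y)-f(x')-f_q(y)\le v_{x'}(q)-f(x').$$
The right-hand side is one of finitely many integers. ∎

**Proof of (C)⇒(A).** Put $u_\varepsilon=\iota$. Obtain $u_{xa}$ from $u_xM(a)$ by replacing every entry more than $B$ above the minimum by $\infty$. The function $g(x)=\min u_x$ is computed by a deterministic automaton $\mathcal D$. Its states are the vectors $u_x-g(x)\in\{0,\dots,B,\infty\}^Q$ with $g(x)<\infty$, and its finite transition weights lie in $[-W,B+W]$.

We always have $u_x\ge v_x$, so $g\ge f$. Under (C), an optimal run on a word has weight at most $f(x)+B\le g(x)+B$ after each prefix $x$. By induction on the prefix, this run is never discarded. Hence $g=f$. ∎

**The algorithm.** By what we have proved, $\mathcal A$ is not determinisable if and only if $f(w)<g(w)$ for some word $w$.

Consider the product graph of $\mathcal A$ and $\mathcal D$, which has at most $V=n(B+2)^n$ vertices. Give each edge its weight in $\mathcal A$ minus its weight in $\mathcal D$. This has absolute value at most $2B$. A word with $f(w)<g(w)$ exists exactly when some walk from the initial vertex

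* reaches a vertex where $\mathcal A$ can read a letter that $\mathcal D$ cannot, or
* has negative weight.

If such a walk exists, it can be taken to be a simple path, possibly followed by $2VB$ turns around a negative cycle. Its length is then $O(V^2B)$.

Guess the walk edge by edge, computing the transitions of $\mathcal D$ as needed. The current vertex, length and weight occupy
$$O(n\log B)=2^{O(n^2\log (n+1))}\log(2W)$$
bits. Savitch's theorem [10] simulates nondeterministic space $s$ in deterministic space $O(s^2)$. So determinisability is in EXPSPACE, and the Theorem is proved. ∎

**Comparison with the constant of [2].** In the notation of [2], the constant is $\mathtt{GAmp}(|S|,0)$. We read the base values of the length functions as $1$, since the printed value $0$ would make the defining products vanish.

Subtracting from each $M(a)$ its least finite entry changes no gap, so we may take $W=\mathtt{GMaxWt}(0)$. If this number is $0$ or $n=1$, then all gaps are $0$ and there is nothing to prove. Otherwise $|S|\ge\max(n,6)$, and the definitions give $\mathtt{GLen}(1,i)\ge2^{64nW\,\mathtt{GLen}(1,i+1)}$. Three applications yield
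$$\mathtt{GAmp}(|S|,0)\ge\mathtt{GLen}(1,1)\ge2^{2^{2^{64nW}}}\ge B.$$
So the Theorem implies the main theorem of [2] with its original constant.
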